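\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{definition}
\newtheorem{nr}{}[section]
\newcommand{\W}{\mathrm{W}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[The Gersten--Witt complex of a ramified ring]
{The hermitian Gersten--Witt complex of a ramified regular local ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The hermitian Witt groups of an Azumaya algebra with involution over an arbitrary
regular local ring containing $1/2$ inject into those of its generic fibre.
The whole Gersten--Witt complex is exact if the ring is geometrically regular over an
excellent regular ring of dimension at most five. For quadratic forms the bound is seven.
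\end{abstract}

\maketitle

\section{Introduction}

Fix a regular local ring $R$ with $1/2\in R$ and fraction field $K$, and an Azumaya
algebra $(A,\tau)$ over $R$ with an involution of the first or second kind. For
$\epsilon=\pm1$, Gille \cite{Gi07,Gi09} has extended the construction of Balmer and
Walter \cite{BW} to obtain a complex
\[
0\to \W_\epsilon(A,\tau)\to \W_\epsilon(A_K,\tau)\to
\bigoplus_{\operatorname{ht}q=1}\W_\epsilon(A_{k(q)},\tau)\to
\bigoplus_{\operatorname{ht}q=2}\W_\epsilon(A_{k(q)},\tau)\to\cdots .
\]
The Gersten conjecture for $(A,\tau)$ predicts that both complexes are exact.

For $(A,\tau)=(R,\mathrm{id})$ it was proved for $\dim R\le4$ in \cite{BW}, in equal
characteristic in \cite{BGPW}, and for unramified $R$ in \cite{Ja}. For general
$(A,\tau)$, Gille and Panin \cite{GP} proved it when $R$ is geometrically regular over a
field or a discrete valuation ring. Without such a hypothesis, Bayer-Fluckiger, First and
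Parimala \cite{BFP} obtained exactness at the last term, the conjecture for $\dim R\le2$,
and the conjecture for $\dim R\le 4$ if $A$ has odd index. First \cite{Fi2} treated
dimension three for involutions of the first kind and index at most two. Very recently
Tursunbaev \cite{Tu} proved Colliot-Th\'el\`ene's conjecture on isotropy, and deduced
that $\W(R)\to\W(K)$ is injective for every $R$.

We prove the following.

\smallskip\noindent{\bf Theorem A.}
{\it Let $R$ and $(A,\tau)$ be arbitrary as above.
\begin{itemize}
\item[(i)] The map $\W_\epsilon(A,\tau)\to\W_\epsilon(A_K,\tau)$ is injective.
\item[(ii)] If $R$ is excellent, the complex is exact at the terms indexed by the
heights $\dim R$, $\dim R-1$ and $\dim R-2$.
\end{itemize}}

\smallskip\noindent{\bf Theorem B.}
{\it Suppose that $R$ is geometrically regular (for instance, essentially smooth) over an
excellent regular ring $S$. The Gersten conjecture holds for every $(A,\tau)$ over $R$ if
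$\dim S\le5$, and for $(R,\mathrm{id})$ if $\dim S\le7$. If $\dim S\le3$, then $S$ need
not be excellent.}

\smallskip
The theorem of \cite{GP} is the case $\dim S\le1$. Theorem B puts no bound on $\dim R$
and no condition on the ramification of $S$. It covers, for example,
\[
\Z_p[[y_1,\dots,y_5,x_1,\dots,x_n]]/(p-f(y))
\]
for every odd prime $p$ and every $f\in(y_1,\dots,y_5)^2$. By \cite[Prop.~8.7]{Fi1},
Theorem A(i) implies the Grothendieck--Serre conjecture for the neutral component of the
unitary group of $(A,\tau)$ over every regular local ring containing $1/2$. For
$(R,\mathrm{id})$, Theorem A(i) is Tursunbaev's result. We claim no novelty for that case,
and we have not compared the two proofs. We do not settle the conjecture in full;
see Remark~\ref{open}.

\smallskip
Here is an outline of the argument. A generically hyperbolic space gives a rational section
of the smooth projective scheme $T$ of its Lagrangians. Gabber's theorem turns this section
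into a morphism $Y\to T$, where $Y$ is regular, projective and of odd generic degree over
$R$. Such a $Y$ is a local complete intersection over $R$, however ramified $R$ is. Passing
to a residual intersection preserves this property and the parity of the degree, and it
\emph{lowers the dimension of the closed fibre}. Repeating this step produces a finite
\'etale multisection of $T$ of odd degree, which gives Theorem A(i).

For Theorem A(ii) we lift a cycle of dimension one or two, up to a boundary and away from a
regular divisor, to a finite $R$-scheme of small embedding dimension. That scheme lies in a
finite \emph{regular} $R$-scheme of dimension two or four, where the spectral sequence and
injectivity show that the cycle bounds. Theorem A gives the conjecture in small dimension,
and Quillen's method carries it along smooth morphisms.

Several ideas are borrowed. Odd degree alterations were applied to quadratic forms by Panin
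and Pimenov \cite{PP}. Linkage as a way of moving cycles goes back to Hironaka \cite{Hi}.
Section~\ref{mainsec} adapts arguments of \cite{Qu,GL,GP,Pa}.

Section~\ref{review} fixes the formalism, and Section~\ref{tech} contains two lemmas on
semilocal rings. Sections~\ref{injsec} and~\ref{cycsec} prove Theorem A, and
Section~\ref{mainsec} proves Theorem B. The construction of multisections is postponed to
Section~\ref{linksec}.

\section{Review of the hermitian Gersten--Witt complex}\label{review}

\begin{nr}{\bf The complex.}
References for this section are \cite{Gi07,Gi09,Gi13}; see also \cite[\S\S4, 5, 7]{GP}.
Schemes are noetherian, separated, of finite dimension, and have $2$ invertible. We write
$A$ for $(A,\tau)$ and for its pull-backs.

Let $Y$ carry such an algebra and a dualizing complex $\omega$ with codimension function
$\mu$. Filter the bounded derived category of coherent $A$-modules by the value of $\mu$ on
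supports. Balmer's localization sequences then give a complex $C(Y)=C(Y,\omega)$ with
\[
C^p(Y)=\bigoplus_{\mu(y)=p}C_y,\qquad
C_y\simeq \W_1(A_{k(y)})\oplus\W_{-1}(A_{k(y)}).
\]
Thus we treat both signs at once. The $y$-component of the differential $\partial$ is
computed over $\cO_{Y,y}$. We call the elements of $C(Y)$ \emph{chains}.

For regular $Y$ and $\omega=\cO_Y$ this is the sum of the two unaugmented Gersten--Witt
complexes, and we write $\Ho^p(Y)$ for its cohomology. On a connected regular semilocal
scheme every dualizing complex is a shift of $\cO_Y$.
\end{nr}

\begin{nr}\label{ops}{\bf Operations.} We use the following standard properties.

(a) \emph{D\'evissage.} For a closed immersion $i:Z\to Y$, the chains supported on $Z$ form
the subcomplex $C(Z,i^!\omega)$. The quotient is $C(Y\setminus Z)$.

(b) \emph{Transfer.} A projective morphism $f:Y'\to Y$ induces, functorially, a morphism of
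complexes $f_*:C(Y',f^!\omega)\to C(Y,\omega)$. It maps $C_y$ to $C_{f(y)}$ by the transfer if
$k(y)/k(f(y))$ is finite, and to zero otherwise.

The references treat finite $f$. The projective case is the same construction applied to
$Rf_*$; compare \cite{CH}. Indeed, represent $\omega$ by a residual complex $I$. The trace
$f_*f^!I\to I$ is a morphism of complexes \cite[VII.2]{Ha}. For a bounded complex $M$ of
$f_*$-acyclic $A$-modules it induces a map
\[
f_*\mathcal{H}om(M,f^!I)\to\mathcal{H}om(f_*M,I).
\]
This map is $A$-linear. It is compatible with biduality, since it is given by pushing forward
pairings, and it is a quasi-isomorphism by Grothendieck duality. Finally, $Rf_*$ respects the
filtrations.

(c) \emph{Pull-back.} An essentially smooth morphism $q:Y\to Z$ induces a morphism of
complexes $q^*:C(Z,\omega)\to C(Y,q^*\omega)$. Its values are supported at generic points of
fibres.

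(d) \emph{Units.} If $t$ is a unit on $Y$, scaling of forms by $t$ is an automorphism
$\la t\ra$ of $C(Y)$. Its action on $C_y$ depends only on $t(y)$.

(e) \emph{Sections.} In (c), let $q$ have relative dimension one. Suppose that a function $t$
defines a Cartier divisor $\Delta\subset Y$ which $q$ identifies with a localization of $Z$.
Then $t$ identifies the dualizing complex of $\Delta$ with a shift of $\omega|_\Delta$. For a
chain $z$, the part of $\partial(\la t\ra q^*z)$ supported on $\Delta$ is $z|_\Delta$, up to a
sign depending only on $\epsilon$ and the degree. This holds because $\partial$ is given by
cones, and the cone of $t$ on $q^*M$ is $M|_\Delta$. It is the computation behind the zero
theorem \cite[Thm.~6.3]{Gi13}.
\end{nr}

\begin{nr}\label{ss}{\bf The spectral sequence.}
Let $B$ be a regular domain with fraction field $K$. There is a spectral sequence
$E_1^{p,q}\Rightarrow\W^{p+q}(A)$, with $d_r$ of bidegree $(r,1-r)$, whose edge map is the
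restriction to $K$. The rows with $q$ odd vanish. The rows with $q\equiv0,2\pmod4$ are the
complexes for $\epsilon=1,-1$. For $A=B$ with trivial involution, only the rows with
$4\mid q$ are nonzero.

Moreover $\W^{1-\epsilon}(A)=\W_\epsilon(A)$ by \cite{Ba}. So for local $B$ the Gersten
conjecture is equivalent to the vanishing of $\Ho^c(B)$ for all $c\ge1$.
\end{nr}

\section{Two technical lemmas}\label{tech}

\begin{nr}\label{odd}{\bf Lemma.}
{\it Let $B'=B[t]/(f)$, with $f$ monic of odd degree $n$. Then
$\W_\epsilon(A)\to\W_\epsilon(A_{B'})$ is injective. If $B'$ is \'etale over $B$, the pull-back
of Gersten--Witt complexes over any open subset of $\Spec B$ is split injective.}

\begin{proof}
The coefficient of $t^{n-1}$ is a generator $s$ of the $B'$-module $\Hom_B(B',B)$. For the
form $s(ab)$, the span of $1,\dots,t^{(n-3)/2}$ is a totally isotropic summand. So this form
is Witt equivalent to $\la1\ra$. By the projection formula, the transfer defined by $s$ is a
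left inverse of the pull-back.
\end{proof}

Let $B$ be a semilocal domain with some finite residue field. We can choose $f$ of
arbitrarily large odd degree, irreducible over each finite residue field and separable over
the others. We call the passage to $B'$ \emph{enlarging the residue fields}. After such a
step, any given nonempty open subsets of affine spaces over the residue fields of $B$ have
rational points. This is how general choices are to be understood below.
\end{nr}

The next lemma is due to Balmer \cite{Ba} and Balmer--Preeti \cite{BP} for $A=B$.

\begin{nr}\label{oddW}{\bf Lemma.}
{\it If $B$ is a regular semilocal domain, then $\W^i(A)=0$ for odd $i$.}

\begin{proof}
If the centre of $A$ is disconnected, all Witt groups of $A$ vanish. So assume it is
connected.

By \cite[\S5]{Ba}, a class is represented by a complex $d:P\to Q$ of projective modules, with
a form given by a map $a:P\to Q^*$. Here $(u,v)\mapsto\la au,dv\ra$ is $\delta$-hermitian, for
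a sign $\delta$ depending on $i$, and $(d,a)$ embeds $P$ as a Lagrangian in the hyperbolic
$(-\delta)$-hermitian space $Q\oplus Q^*$. In particular $P$ and $Q^*$ have the same constant
reduced rank.

A homotopy replaces $a$ by $a+\chi d$, where $\chi:Q\to Q^*$ is any $\delta$-hermitian form.
If $a+\chi d$ is invertible, the subcomplex $Q$ is a Lagrangian and the class is zero. Forms
over the residue fields lift simultaneously to $B$. So it suffices to find such a $\chi$ over
each residue field.

Over a residue field put $N=\ker a$. Then $d$ is injective on $N$, and the image of $a$ is the
annihilator of $dN$. Hence $N^*\simeq\operatorname{coker}a\simeq N$. Suppose that $dN$ carries
a nondegenerate $\delta$-hermitian form, and extend it by zero on a complement to get $\chi$.
The images of $a$ and $\chi$ meet trivially. Thus $(a+\chi d)u=0$ forces first $u\in N$ and
then $u=0$. So $a+\chi d$ is invertible.

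A module isomorphic to its dual carries such a form, with one exception: $\tau$ is of the
first kind, $A$ is split over the residue field, $\delta$-hermitian forms correspond to
alternating forms, and $N$ has odd reduced rank. In that case $Q\oplus Q^*$ is of orthogonal
type. The parity of the reduced rank of the intersection of two Lagrangians is then locally
constant. So $\ker a$ has odd reduced rank at every point of $\Spec B$. The index of $A_K$ is
therefore odd. It is also a power of two, so $A_K$ is split.

Since $B$ is regular, $A$ is then trivial in the Brauer group, and it has a projective module
$P_0$ of reduced rank one. Add the acyclic complex $\mathrm{id}:P_0\to P_0$ with $a=0$. This
does not change the class, and it makes the parity even everywhere.
\end{proof}
\end{nr}

\section{Injectivity}\label{injsec}

\begin{nr}{\bf Approximable rings.}
Call a regular semilocal ring \emph{approximable} if it is a filtered colimit of regular rings
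essentially of finite type over $\Z$. Popescu \cite{Po19} has shown that every regular local
ring is a filtered colimit of regular local rings essentially of finite type over $\Z$. So
regular local rings are approximable.
\end{nr}

The following lemma is proved in Section~\ref{linksec}.

\begin{nr}\label{multi}{\bf Lemma.}
{\it Let $B$ be an approximable regular semilocal domain with $1/2\in B$ and fraction field
$K$. Let $T$ be a smooth projective $B$-scheme with $T(K)\neq\emptyset$. Then
$T(B')\ne\emptyset$ for some finite \'etale $B$-algebra $B'$ of odd degree.}
\end{nr}

\begin{nr}\label{inj}{\bf Theorem.}
{\it For $B$ as in Lemma~\ref{multi}, the map $\W_\epsilon(A)\to\W_\epsilon(A_K)$ is
injective. In particular, Theorem A(i) holds.}

\begin{proof}
Let $(M,h)$ represent a class in the kernel, so that $h_K$ has a Lagrangian. The Lagrangians
of $h$ are parametrized by a closed subscheme $T$ of a Grassmannian. \'Etale locally on $B$,
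Morita equivalence identifies $T$ with an orthogonal or symplectic Grassmannian, or with a
disjoint union of ordinary Grassmannians. So $T$ is smooth and projective.

By Lemma~\ref{multi}, $h$ becomes metabolic over a finite \'etale algebra $B'$ of odd degree.
After enlarging the residue fields, $B'$ is generated by one element. Now apply
Lemma~\ref{odd} to both extensions.
\end{proof}
\end{nr}

\begin{nr}\label{low}{\bf Corollary.}
{\it Let $B$ be a regular semilocal ring.
\begin{itemize}
\item[(i)] If $\Ho^j(B)=0$ for $j\ge4$, then $\Ho^1(B)=0$.
\item[(ii)] If $B$ is approximable and $\Ho^j(B)=0$ for $j\ge5$, then $\Ho^2(B)=0$.
\item[(iii)] If $B$ is approximable, $(A,\tau)=(B,\mathrm{id})$ and $\Ho^j(B)=0$ for $j\ge5$,
then $\Ho^c(B)=0$ for all $c\geq1$.
\end{itemize}}

\begin{proof}
We may assume that $B$ is a domain. In \ref{ss}, a nonzero $d_r$ with $r\ge2$ has $r\ge3$, and
$r\ge5$ in case (iii). So in each case the groups $E_2^{c,q}$ in question neither receive nor
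support a differential. They are therefore subquotients of the kernel of
$\W^{c+q}(A)\to\W^{c+q}(A_K)$. This kernel vanishes by Lemma~\ref{oddW} for odd $c$, and by
Theorem~\ref{inj} for even $c$.
\end{proof}
\end{nr}

\section{Cycles of dimension at most two}\label{cycsec}

\begin{nr}\label{notn}{\bf Notation.}
Let $(R,\m,k)$ be regular local of dimension $d\ge1$. Fix $x\in\m\setminus\m^2$, and put
$X=\Spec R$ and $U=\Spec R[1/x]$. For $f:Y\to X$ of finite type, let $Y_0$ be the closed fibre
and $Y_U=f^{-1}(U)$.

We use the dualizing complex $f^!\cO_X$, and write $C_n(Y)=C^{d-n}(Y)$, with homology
$\Ho_n(Y)$. A point $y$ contributes to $C_n(Y)$ when
\[
\dim\overline{\{f(y)\}}+\operatorname{trdeg}(k(y)/k(f(y)))=n.
\]

Let $B$ be a regular semilocal $R$-algebra in which $x$ is a regular parameter at every maximal
ideal. By \ref{ops}(a) there is an exact sequence $\Ho^c(B)\to\Ho^c(B[1/x])\to\Ho^c(B/x)$.
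So Corollary~\ref{low} gives
\begin{align}
\Ho^1(B[1/x])&=0\quad\text{if }\dim B=2,\label{e1}\\
\Ho^2(B[1/x])&=0\quad\text{if }\dim B=4\text{ and $B$, $B/x$ are approximable.}\label{e2}
\end{align}
\end{nr}

\begin{nr}\label{embed}{\bf Lemma.}
{\it Let $m<d$. Let $W$ be a finite $X$-scheme of embedding dimension at most $m-1$ at every
closed point. Then $W$ is a closed subscheme of a finite $X$-scheme $\Spec B$ with the
following properties: $B$ is regular, its maximal ideals have height $m$, the element $x$ is a
regular parameter at each of them, and $B$ and $B/x$ are approximable.}

\begin{proof}
Embed $W$ in $P=\PP^N_X$, with ideal $I$. Put $r=d+N-m$, so that $r\geq N+1$. At a closed point
$y$ of $W$, the image of $I$ in $\m_y/(\m_y^2+(x))$ has dimension at least $r$.

By Serre vanishing, a section of a high twist of $I$ can be prescribed in the fibres of $I$ at
finitely many closed points. So we can successively choose forms $\sigma_1,\dots,\sigma_r$
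in $I$ such that:
\begin{itemize}
\item they are linearly independent in each $\m_y/(\m_y^2+(x))$;
\item $\sigma_i$ does not vanish identically on any component of
$P_0\cap V(\sigma_1,\dots,\sigma_{i-1})$ that is not contained in $W$.
\end{itemize}
Since $r>N$, the closed fibre of $Y=V(\sigma_1,\dots,\sigma_r)$ has the same points as $W_0$.
Hence $Y=\Spec B$ is finite over $X$. The first condition gives the assertions on heights and
regular parameters.

Write $R$ as a filtered colimit of regular local rings $R_i$ essentially of finite type over
$\Z$, with local transition maps. For large $i$ the same equations define a finite
$R_i$-scheme $\Spec B_i\subset\PP^N_{R_i}$. Every closed point $y_i$ of it is the image of a
closed point $y$ of $Y$. The elements $\sigma_1,\dots,\sigma_r,x$ are independent in
$\m_{y_i}/\m_{y_i}^2$, because their images in $\m_y/\m_y^2$ are. So $B_i$ and $B_i/x$ are
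regular. Their colimits are $B$ and $B/x$.
\end{proof}
\end{nr}

\begin{nr}\label{line}{\bf Lemma.}
{\it Let $F$ be a field. A chain supported at closed points of $\PP^1_F$ is a boundary if its
transfer to $\Spec F$ is zero.}

\begin{proof}
A closed point $y\in\Aff^1_F$ is the image of a rational point $y'\in\Aff^1_{k(y)}$. By
\ref{ops}(c)--(e), every element of $C_{y'}$ is a boundary on $\Aff^1_{k(y)}$. By transfer,
every element of $C_y$ is a boundary on $\Aff^1_F$. So the given chain is equivalent to one
supported at $\infty$. The transfer is injective on $C_\infty$, and it kills boundaries.
\end{proof}
\end{nr}

\begin{nr}\label{surface}{\bf Lemma.}
{\it Let $R$ be excellent, and let $z\in C_2(U)$ be a cycle. Then $z$ is the transfer of a cycle
in $C_2(W_U)$ for a projective $X$-scheme $W$ with the following properties: $W$ is reduced of
pure dimension two, $\dim W_0\le1$, and $W$ is regular at all points of $W_0$ except for
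finitely many closed points, at which it has embedding dimension three.}

\begin{proof}
The closure of the support of $z$ in $U$ is a curve. Lift $z$ to a chain on its normalization
$C$. Let $u\in U$ be a closed point over which this chain has nonzero boundaries
$\gamma_j\in C_{y_j}$. The transfers of the $\gamma_j$ to $u$ add up to zero. We cancel the
$\gamma_j$ by attaching projective lines lying over $u$.

For each $j$ choose a tower of simple extensions
$k(y_j)=F_0\supset F_1\supset\dots\supset F_s=k(u)$. Glue $y_j$ to a closed point of
$\Aff^1_{F_1}\subset\PP^1_{F_1}$ with residue field $F_0$. By Lemma~\ref{line}, this line
carries a chain whose boundary is $-\gamma_j$ at the glued point, the transfer of $\gamma_j$
at $\infty$, and zero elsewhere. Continue from $\infty$ along the tower.

For each $j$ we are left with one boundary term, at a point with residue field $k(u)$. These
terms have total transfer zero. The field $k(u)$ is infinite, so we can glue these points to
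distinct rational points of one more line $\PP^1_{k(u)}$. Lemma~\ref{line} then cancels the
terms. Doing this for every $u$ gives a curve $\Gamma$, projective over $U$, with a cycle
whose transfer is $z$. It consists of regular curves glued at disjoint pairs of points.

Each component of $\Gamma$ has a regular two-dimensional projective model over $X$. For the
components of $C$ this is Lipman's theorem \cite{Li}. For $\PP^1_F$, take the projective line
over the normalization of $\overline{\{u\}}$ in $F$. After blowing up closed points, the
closures of the gluing points are regular and pairwise disjoint. The closure of a gluing point
$y$ over $u$ is then the normalization of $\overline{\{u\}}$ in $k(y)$.

So we can glue the models along these curves \cite{Fe}. This gives a proper $X$-scheme $W$ with
$W_U=\Gamma$. The gluing curves are finite over $X$, so line bundles on them are trivial. Hence
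ample line bundles on the models glue, and $W$ is projective. Two regular local surfaces glued
along a regular curve have embedding dimension three.
\end{proof}
\end{nr}

\begin{nr}\label{top}{\bf Theorem.}
{\it If $R$ is excellent, then $\Ho_n(X)=0$ for $n\le2$ and $n<d$. For $n=0$ excellence is not
needed.}

\begin{proof}
If $d-n\le2$, this is Corollary~\ref{low}. Let $d\geq n+3$. We use induction on $d$ and the
exact sequence
\[
\Ho_n(\Spec R/x)\to\Ho_n(X)\to\Ho_n(U).
\]
It suffices to prove that $\Ho_n(U)=0$. For $n=0$ this is trivial.

\smallskip\noindent{\it Case $n=1$.}
A chain $z\in C_1(U)$ lifts to $W_U$, where $W$ is the normalization of the closure of its
support in $X$. Embed $W$ in $\Spec B$ by Lemma~\ref{embed} with $m=2$. By \eqref{e1} the lift
is a boundary on $\Spec B[1/x]$. By transfer, $z$ is a boundary.

\smallskip\noindent{\it Case $n=2$.}
Here $d\geq5$. Let $z\in C_2(U)$ be a cycle, and lift it to a cycle $z_W$ as in
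Lemma~\ref{surface}. Embed $W$ in $P=\PP^N_X$, with ideal $I$. Locally $W$ is a hypersurface in
a regular scheme, so $I/I^2$ is a vector bundle of rank $d+N-2$. Let $\Xi$ be the set of generic
points of the one-dimensional components of $W_0$.

Put $r=d+N-3$, and take $r$ general sections of a globally generated twist of $I$. We may
enlarge the residue field for this, by Lemma~\ref{odd}. The sections have the following
properties.
\begin{itemize}
\item[(1)] They are independent in the fibre of $I/I^2$ at every point of $W_0$. Indeed,
dependence occurs in codimension two, and $\dim W_0\le1$.
\item[(2)] They are independent in $\m_y/\m_y^2$ at the finitely many singular points
$y\in W_0$ of $W$. Indeed, the image of $I$ there has dimension $r$.
\item[(3)] They are independent in $\m_\xi/(\m_\xi^2+(x))$ for $\xi\in\Xi$. Indeed, $W$ is
regular at $\xi$, so the image of $I$ there has dimension at least $r$.
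\item[(4)] They have no common zero on $P_0\setminus W_0$, since $r>N$.
\end{itemize}
Let $Y\supset W$ be their zero scheme. By (4), $Y_0$ and $W_0$ have the same points. By (1) and
(2), $Y$ is regular of dimension three.

By (3), formula \eqref{e1} applies to the semilocal ring of $Y$ at $\Xi$. So there is a chain
$w\in C_3(Y_U)$ such that $z'=z_W-\partial w$ has no component at a generization of a point of
$\Xi$. (If $\Xi$ is empty, take $w=0$.) The closure $W'\subset Y$ of the support of $z'$ misses
$\Xi$. It therefore has finite closed fibre, and is finite over $X$. Its embedding dimension is
at most three, because it lies in $Y$.

Embed $W'$ in $\Spec B$ by Lemma~\ref{embed} with $m=4$. By \eqref{e2}, $z'$ is a boundary on
$\Spec B[1/x]$. So its transfer to $U$ is a boundary. This transfer differs from $z$ by the
boundary of the transfer of $w$.
\end{proof}
\end{nr}

\begin{nr}\label{small}{\bf Corollary.}
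{\it The Gersten conjecture holds if $\dim R\le3$, or if $R$ is excellent and $\dim R\le5$. It
holds for $(R,\mathrm{id})$ if $R$ is excellent and $\dim R\le7$.}

\begin{proof}
Theorem~\ref{top} gives $\Ho^j(R)=0$ for $j\geq3$ in the first two cases, and for $j\ge5$ in the
last. Now apply Corollary~\ref{low} and \ref{ss}.
\end{proof}

Theorem A(ii) follows from Theorem~\ref{top} if $d\ge3$, and from this corollary if $d\le2$.
\end{nr}

\section{The main theorem}\label{mainsec}

\begin{nr}\label{smooth}{\bf Proposition.}
{\it Let $S\to R$ be an essentially smooth local homomorphism of regular local rings, and put
$\eta=\m_SR$. If the Gersten conjecture holds for $A$ over $R_\eta$, then it holds for $A$ over
$R$.}

\begin{proof}
Put $X=\Spec R$, and let $z\in C^c(X)$ be a cycle for one of the two signs, with $c\ge1$. Its
restriction to $R_\eta$ is a boundary. After subtracting a boundary, we may therefore assume
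that $\eta$ is not in the closure of the support of $z$. We may also assume that $z\neq0$.

Write $X$ as a localization of a smooth affine $S$-scheme $\mathcal X$ of relative dimension $n$
with irreducible closed fibre. We choose $\mathcal X$ so that $A$ is defined on it and $z$ is a
cycle on it. The closure $Z\subset\mathcal X$ of the support of $z$ is nowhere dense in the
closed fibre. In particular $n\geq1$.

Apply Quillen's normalization lemma \cite[\S7, Lem.~5.12]{Qu} to the closed fibre, and lift the
resulting functions. After shrinking $\mathcal X$, we get a smooth morphism
$\mathcal X\to\Aff^{n-1}_S$ of relative dimension one which is quasi-finite on $Z$. Put
\[
Y=X\times_{\Aff^{n-1}_S}Z,\qquad \Delta=X\times_{\mathcal X}Z\subset Y .
\]
The projection $p:Y\to X$ is quasi-finite. The projection $q:Y\to Z$ is essentially smooth of
relative dimension one. The local scheme $\Delta$ is a Cartier divisor on $Y$. It is embedded in
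$X$ by $p$, and identified with a localization of $Z$ by $q$.

Near $\Delta$, the isomorphisms $p^*A\simeq q^*A$ of algebras with involution form a smooth
$Y$-scheme. The identity is a section of it over $\Delta$. So, after replacing $Y$ by an affine
\'etale neighbourhood of $\Delta$, we may identify $p^*A$ with $q^*A$, by the identity on
$\Delta$.

By Zariski's main theorem, $Y$ is open in a finite $X$-scheme $\bar p:\bar Y\to X$. The divisor
$\Delta$ is finite over $X$, so it is closed in $\bar Y$. Two dualizing complexes are locally
isomorphic up to a shift. Shrinking $Y$ around $\Delta$, we therefore identify
$\bar p^{\,!}\cO_X|_Y$ with a shift of $q^*\omega_Z$, where $\omega_Z$ is the dualizing complex
induced from $\mathcal X$.

Let $J$ be the ideal of $\Delta$ in $\bar Y$. A generator of $J/J^2$ gives, by \ref{ops}(e), a
second identification of the two dualizing complexes on $\Delta$ induced by $p$ and $q$. It
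differs from the canonical one by a unit. Rescale the generator so that this unit is $1$.

The scheme $\bar Y$ is semilocal. By the Chinese remainder theorem, the generator lifts to some
$t\in J$ which takes the value $1$ on $\bar Y\setminus Y$ and at all closed points outside
$\Delta$. Then $t$ generates $J$.

Regard the cycle $q^*z$ on $Y$ as a chain $v$ on $\bar Y$, and put
\[
w=\la t\ra v-v .
\]
At a point $y\notin\Delta$, the component of $\partial w$ is $(\la t(y)\ra-1)(\partial v)_y$, by
\ref{ops}(d). This is zero: if $y\in Y$ then $(\partial v)_y=0$, and if $y\notin Y$ then
$t(y)=1$. On $\Delta$ we have $\partial w=\pm z$ by \ref{ops}(e). Hence
$z=\pm\partial(\bar p_*w)$, and we conclude by \ref{ss}.
\end{proof}
\end{nr}

\begin{nr}{\bf Proof of Theorem B.}
Localizing $S$, we may assume that $S\to R$ is local. Suppose first that $R$ is essentially
smooth over $S$. Then $\dim R_\eta=\dim S$, and $R_\eta$ is excellent if $S$ is. So the theorem
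follows from Corollary~\ref{small} and Proposition~\ref{smooth}.

The general case follows by Panin's limit argument \cite{Pa}, as in \cite{GP}. We use induction
on $\dim R$, the case of a field being trivial. If $S$ is a field, replace it by its prime field
and choose $t\in\m_R\setminus\m_R^2$. Otherwise choose $t\in\m_S\setminus\m_S^2$.

By Popescu's theorem \cite{Po86}, $R$ is a filtered colimit of essentially smooth local
$S$-algebras $R_i$. We may assume that $t$ and $A$ are defined over all of them. The first case
applies to $R_i$, to $R_i/t$, and to all local rings of $R_i[1/t]$. By \ref{ops}(a) it follows
that $\Ho^c(R_i[1/t])=0$ for $c\ge1$.

By induction, the conjecture also holds for $R/t$ and for all local rings of $R[1/t]$. So on
$\Spec R[1/t]$ and on each $\Spec R_i[1/t]$, the Gersten--Witt complex is a flasque resolution
of the Zariski sheaf associated with $\W_1(A)\oplus\W_{-1}(A)$. The cohomology of these sheaves
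commutes with the colimit. Hence $\Ho^c(R[1/t])=0$ for $c\ge1$.

The exact sequence $\Ho^{c-1}(R/t)\to\Ho^c(R)\to\Ho^c(R[1/t])$ now gives $\Ho^c(R)=0$ for
$c\ge2$. Finally $\Ho^1(R)=0$ by Corollary~\ref{low}(i).\qed
\end{nr}

\section{Proof of Lemma~\ref{multi}}\label{linksec}

\begin{nr}\label{adm}{\bf An alteration.}
Write $B$ as a filtered colimit of regular semilocal domains $B_i$, essentially of finite type
over $\Z[1/2]$. The field $K$ is the colimit of the localizations of the $B_i$ at the kernels of
$B_i\to B$. So for large $i$, the scheme $T$ descends to a smooth projective $B_i$-scheme with a
point over the fraction field of $B_i$. Finite \'etale multisections pull back. We may therefore
assume that $B$ is essentially of finite type over $\Z[1/2]$. We may also assume that $T$ is
connected. Put $X=\Spec B$.

Call a projective $X$-scheme $Y$ with an $X$-morphism to $T$ \emph{admissible} if $Y\to X$ is a
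local complete intersection morphism of virtual relative dimension zero. This means that every
closed embedding of $Y$ in a smooth $X$-scheme of pure relative dimension $r$ is a regular
embedding of codimension $r$. The generic fibre $Y_K$ is then finite, and we write $\deg Y$ for
its degree over $K$. Let $e(Y)$ be the largest dimension of a fibre of $Y$ over a closed point
of $X$.

We use Gabber's theorem \cite[Thms.~2.1 and 2.4]{IT} in the following form. An integral separated
scheme of finite type over $\Z[1/2]$ receives a projective, surjective, generically finite
morphism of odd degree from a regular integral scheme.

Apply it to a finite type model of the closure in $T$ of the given $K$-point, and localize. We
obtain $Y\to T$, with $Y$ regular, integral, projective and generically finite of odd degree
over $X$. A closed immersion of regular schemes is a regular embedding, so $Y$ is admissible.
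\end{nr}

\begin{nr}\label{link}{\bf Lemma.}
{\it Let $Y$ be admissible of odd degree. After enlarging the residue fields, there is an
admissible $Y'$ of odd degree with the following properties. If $e(Y)>0$, then $e(Y')<e(Y)$. If
$e(Y)=0$, then $Y'$ is finite \'etale over $X$.}

\begin{proof}
Using the morphism to $T$, embed $Y$ in $Q=T\times_X\PP^N_X$, with $N\ge1$. Let $r\geq1$ be the
relative dimension of $Q$, so that the embedding is regular of codimension $r$.

Let $\tilde Q$ be the blow-up of $Q$ along $Y$. It is a local complete intersection over $X$ of
virtual relative dimension $r$, and so it is Cohen--Macaulay. The exceptional divisor $E$ is a
$\PP^{r-1}$-bundle over $Y$. For a closed point $s\in X$, the fibre $\tilde Q_s$ is the union of
$Q_s\setminus Y_s$ and $E_s$. Therefore
\begin{equation}\label{dim}
\dim\tilde Q_s\le\max\{r,\ e(Y)+r-1\}.
\end{equation}

Choose an ample line bundle $H$ on $Q$ and a large \emph{even} integer $m$ such that
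$L=H^{\otimes m}(-E)$ is very ample on $\tilde Q$. Successively choose sections
$\sigma_1,\dots,\sigma_r$ of $L$, such that $\sigma_i$ vanishes identically on no irreducible
component of $V(\sigma_1,\dots,\sigma_{i-1})$ or of its closed fibres. It suffices to ask for
nonvanishing at one closed point of each such component. These are nonempty open conditions over
the residue fields, and the Chinese remainder theorem combines them.

Since $\tilde Q$ is Cohen--Macaulay, the $\sigma_i$ form a regular sequence. So
$Y'=V(\sigma_1,\dots,\sigma_r)$, with its projection to $T$, is admissible. By \eqref{dim},
$e(Y')\le\max\{0,e(Y)-1\}$.

To compute the degree, note that $H$ is trivial on $E_K$, and that $\cO(-E)$ restricts to
$\cO(1)$ on the projective bundle $E_K\to Y_K$. Hence
\[
\deg Y'=(L^r)_{\tilde Q_K}=m^r(H^r)_{Q_K}-\deg Y,
\]
which is odd.

Now suppose that $e(Y)=0$, and choose the sections differently. We have $\dim E_s\le r-1$, and
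$Q_s\setminus Y_s$ is smooth of dimension $r$. By Bertini's theorem, $r$ general sections of $L$
have no common zero on $E_s$ and meet transversally on $Q_s\setminus Y_s$, for every closed
point $s$. Their zero scheme $Y'$ is proper over $X$. By the Jacobian criterion it is \'etale at
all points of its closed fibres. So it is finite \'etale, and its degree is given by the same
formula.
\end{proof}
\end{nr}

\begin{nr}{\bf End of the proof.}
Start with the admissible scheme of \ref{adm}, and apply Lemma~\ref{link} repeatedly. After
finitely many steps we obtain a finite \'etale scheme of odd degree which maps to $T$. Each
enlargement of the residue fields made along the way is also finite \'etale of odd degree. This
proves Lemma~\ref{multi}, and with it Theorems A and B.\qed
\end{nr}

\begin{nr}\label{open}{\bf Remark.}
The Gersten conjecture for an arbitrary ramified regular local ring is not proved here. For an
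excellent ring of dimension $d$ not covered by Theorem B, we do not prove exactness at the terms
indexed by the heights $0,\dots,d-3$. By Corollary~\ref{low}, the first undecided cases for
excellent rings amount to the vanishing of $\Ho^3$ in dimension six, and, for quadratic forms,
of $\Ho^5$ in dimension eight. Both concern cycles of dimension three.
\end{nr}

\end{document}
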